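\documentclass{amsart}
\usepackage{amssymb, amscd}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Dcal{{\mathcal D}}
\def\Ecal{{\mathcal E}}
\def\Hcal{{\mathcal H}}
\def\Ocal{{\mathcal O}}
\def\Qcal{{\mathcal Q}}
\def\Xcal{{\mathcal X}}
\def\At{\tilde{\mathcal A}}
\def\Sp{\mathrm{Sp}}
\def\SL{\mathrm{SL}}
\def\Sym{\mathrm{Sym}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The integral tautological ring]{The Integral Tautological Ring\\
of the Moduli Space of Abelian Varieties}
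\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $g$ and at every regular prime including $2$, all
relations between the Chern classes of the Hodge bundle in the integral
cohomology of a toroidal compactification of $\Acal_g$. The resulting
presentation holds over $\ZZ$ for $g\le 33$ and fails for $g=34$. It holds at a
prime $\ell$ for all $g$ if and only if $\ell$ is regular. The proof rests on an
integral form of the Hirzebruch--Mumford proportionality theorem.
\end{abstract}

\maketitle

\section{Introduction}

We write $\Acal_g$ for the moduli stack of principally polarized complex abelian
varieties of dimension $g$ and $\At_g$ for a smooth toroidal compactification of
it \cite{F-C}. Cohomology always means cohomology of the stack, so that
$H^*(\Acal_g,\ZZ)$ is the cohomology of the group $\Sp_{2g}(\ZZ)$. The Chern
classes $\lambda_i$ of the Hodge bundle $\EE$ generate subrings of
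$H^*(\At_g,\ZZ)$ and $H^*(\Acal_g,\ZZ)$, which we call the \emph{integral
tautological rings}. Define polynomials $r_{2i}$ by
$$
(1+\lambda_1+\ldots+\lambda_g)(1-\lambda_1+\ldots+(-1)^g\lambda_g)
=1+r_2+r_4+\ldots+r_{2g}.
$$
They are the Chern classes of the de Rham bundle.

With rational coefficients the relations between the $\lambda_i$ are generated
by the $r_{2i}$ on $\At_g$, and by the $r_{2i}$ and $\lambda_g$ on $\Acal_g$,
see \cite{M}, \cite{vdG} and \cite{E-V}. With integral coefficients these are
torsion classes, and Ekedahl and van der Geer \cite{E-G} began the study of their
orders. Write
$$
|\zeta(1-2i)|/2=u_i/n_i
$$
in lowest terms, so that $n_1,n_2,n_3,\ldots=24,240,504,\ldots$. They bounded the
order of $\lambda_g$ on $\Acal_g$ from both sides. Using a result of Grothendieck
\cite{Gr} they also showed that the order of $r_{2i}$ on $\Acal_g$ is $n_i$ or
$n_i/2$. The recent preprint \cite{Ord} returns to the order of $\lambda_g$ and
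gives integral refinements of Mumford's relations. Whole integral Chow rings are
known in small genus, by Larson \cite{L} for $\overline{\mathcal M}_2$ and by
Bishop \cite{Bi} for $\Acal_3$.

Behind the order of a single class lies the problem of finding \emph{all}
integral relations, for every $g$. The natural candidates for the two
tautological rings are
$$
T_g=\ZZ[\lambda_1,\ldots,\lambda_g]/(n_1r_2,\,n_2r_4,\ldots,n_gr_{2g})
\qquad\text{and}\qquad T_g^\circ=T_g/(n_g\lambda_g).
$$
We show that there is a homomorphism $T_g\to H^*(\At_g,\ZZ)$. Our main result,
Theorem \ref{main}, says that \emph{it is injective at a prime $\ell$ for all $g$
if and only if $\ell$ is regular}, where $2$ counts as regular. Moreover,
\emph{$T_g$ is the integral tautological ring of $\At_g$ for $g\le 33$, but not
for $g=34$}. On $\Acal_g$, and at a regular prime $\ell$, we prove that
$T_g^\circ$ is the tautological ring in degrees $<2g$, and in all degrees if
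$\ell$ is odd and $2g<\ell(\ell-1)$. Modulo an odd regular prime it is the
tautological ring for every $g$.

The rational results come from a comparison with the compact dual. For the
torsion we take the compact dual $Y$ in an auxiliary characteristic $p$, together
with the action of $\Sp_{2g}(\FF_p)$. In the second section we find $T_g$ inside
the equivariant cohomology of $Y$. In the third section we use the reduction of
Scholze's Hodge--Tate period map \cite{Sch}, in the form given by Pilloni and
Stroh \cite{P-S} and studied by Andreatta \cite{A}, to split this cohomology off
the cohomology of $\At_g$. The fourth and fifth sections contain the
presentations, and in the last section we construct an extra relation at each
irregular prime. The idea that a finite field and a compact group together model
the integers at a regular prime comes from $K$-theory, see \cite{B-K} for the
stable symplectic group. Irregular primes have appeared in the cohomology of
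$\Sp_{2g}(\ZZ)$ in the work of Brown \cite{Br} and of Feng, Galatius and
Venkatesh \cite{FGV}.

Three questions remain open. We do not find all relations at an irregular prime.
On $\Acal_g$ we do not find the relations of degree $\ge 2g$ when $\ell=2$ or
$2g\ge\ell(\ell-1)$. Finally, our independence results hold a fortiori in the
Chow ring, but in characteristic $0$ we prove the relations $n_ir_{2i}=0$ only in
cohomology.

\section{The Chern classes on the Lagrangian Grassmannian}

We begin with some notation. Fix a prime $\ell$. If $\ell=2$ let $p=3$, and
otherwise let $p$ be an odd prime which is a primitive root modulo $\ell^2$. By
the theorem of von Staudt we have
\begin{equation}\label{staudt}
v_\ell(n_i)=v_\ell(p^{2i}-1)\qquad\text{for all } i\ge 1 .
\end{equation}
For odd $\ell$ we put $h=(\ell-1)/2$. Then $\ell^a$ divides $n_i$, for $a\ge1$,
exactly when $h\ell^{a-1}$ divides $i$. By Kummer's criterion and congruences,
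$\ell$ divides some $u_i$ if and only if it is irregular, and then it divides
some $u_s$ with $s<h$.

The ring $S_g=\ZZ[\lambda_1,\ldots,\lambda_g]/(r_2,\ldots,r_{2g})$ is the
cohomology ring of the Lagrangian Grassmannian. The square-free monomials
$\lambda_I$ form a basis of it, $\lambda_1\cdots\lambda_g$ is the class of a
point, and $S_g/(\lambda_g)=S_{g-1}$. It follows that
$\ZZ[\lambda_1,\ldots,\lambda_g]$ is free over the polynomial ring
$\ZZ[r_2,\ldots,r_{2g}]$ with basis $\{\lambda_I\}$. It is also free over the
polynomial ring $\ZZ[r_2,\ldots,r_{2g-2},\lambda_g]$.

Let $V=\FF_p^{2g}$ with its standard symplectic form, let $G=\Sp(V)$, and let $k$
be an algebraic closure of $\FF_p$. Let $Y$ be the variety over $k$ of Lagrangian
subspaces of $V\otimes k$. It carries the $G$-equivariant exact sequence
$$
0\to\Qcal^\vee\to V\otimes\Ocal_Y\to\Qcal\to 0 .
$$
Over $k$ we use \'etale cohomology, with Tate twists trivialized. A
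representation over $k$ of a finite group $H$ has Chern classes in
$H^*(H,\ZZ_\ell)$, and a Frobenius twist multiplies $c_j$ by $p^j$. The next two
results are in the spirit of Quillen's computations \cite{Q}. We include proofs
as we need integral coefficients and the prime $2$.

\begin{lemma}\label{sl2}
For a power $q$ of $p$ we have
$H^*(\SL_2(\FF_q),\ZZ_\ell)=\ZZ_\ell[z]/((q^2-1)z)$, where $z$ is the second
Chern class of the standard representation.
\end{lemma}

\begin{proof}
Put $H=\SL_2(\FF_q)$. As $\SL_2\to\AA^2-\{0\}$ is an affine line bundle, the
stack $[(\AA^2-\{0\})/H]$ has the cohomology of $H\backslash\SL_2$. The Lang map
identifies this quotient with $\SL_2$, which has the cohomology of a $3$-sphere.
The Lang map acts on the primitive group $H^3(\SL_2)$ as multiplication by
$q^2-1$. The Gysin sequence therefore shows that $H^j(H,\ZZ_\ell)=0$ for
$j=1,2,3$ and that $H^4(H,\ZZ_\ell)=\ZZ_\ell/(q^2-1)$ is generated by $z$. It
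also shows that multiplication by $z$ is bijective in positive degrees.
\end{proof}

\begin{proposition}\label{model}
Sending $\lambda_i$ to $c_i(\Qcal)$ defines an injective homomorphism
$T_g\otimes\ZZ_\ell\to H^*_G(Y,\ZZ_\ell)$. The image of $r_{2i}$ is the pullback
of $c_{2i}(V)\in H^*(G,\ZZ_\ell)$.
\end{proposition}

\begin{proof}
The last assertion follows from the exact sequence. Since $V$ is isomorphic to
its Frobenius twist, $p^{2i}-1$ kills $c_{2i}(V)$. By (\ref{staudt}) the
homomorphism is thus well defined. By Leray--Hirsch the $\lambda_I$ form a basis
of $H^*_G(Y,\ZZ_\ell)$ over $H^*(G,\ZZ_\ell)$. So it suffices to prove that
$$
\ZZ_\ell[r_2,\ldots,r_{2g}]/(n_1r_2,\ldots,n_gr_{2g})\to H^*(G,\ZZ_\ell)
$$
is injective. The source is the direct sum of the cyclic groups generated by the
monomials, and these are finite in positive degree. A non-zero kernel would
contain an element $x$ of order $\ell$. Write $x=\sum_{a\ge1}\ell^{a-1}P_a$,
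where $P_a$ is a combination of monomials of order exactly $\ell^a$ with
coefficients in $\{0,\ldots,\ell-1\}$.

Let $a$ be minimal with $P_a\ne0$, let $e$ be minimal with $\ell^a\mid n_e$, and
put $m=[g/e]$ and $q=p^e$. By (\ref{staudt}), $P_a$ is a polynomial in
$r_{2e},r_{4e},\ldots,r_{2me}$. Restriction of scalars embeds $H=\SL_2(\FF_q)^m$
in $G$. By Lemma \ref{sl2} the cohomology of $\SL_2(\FF_q)$ with coefficients in
$\ZZ/\ell^a$ is free over $\ZZ/\ell^a$. The K\"unneth formula then shows that
$H^*(H,\ZZ/\ell^a)$ contains the polynomial ring $(\ZZ/\ell^a)[z_1,\ldots,z_m]$.
The restriction of $V\otimes k$ to $H$ is the sum of a trivial representation and
of the Frobenius twists of the $m$ standard representations. Hence
$$
c(V)|_H=\prod_{i=1}^m\prod_{j=0}^{e-1}(1+p^{2j}z_i)\equiv
\prod_{i=1}^m(1\pm z_i^e)\pmod\ell .
$$
For odd $\ell$ the congruence holds because $p^2$ has order $h$ modulo $\ell$ and
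$e=h\ell^{a-1}$. For $\ell=2$ it holds because $e$ is a power of $2$. So modulo
$\ell$ the classes $r_{2e},\ldots,r_{2me}$ become, up to sign, the elementary
symmetric functions of the $z_i^e$, and these are algebraically independent. The
image of $x$ in $H^*(H,\ZZ/\ell^a)$ is that of $\ell^{a-1}P_a$, which is
therefore non-zero. This is a contradiction.
\end{proof}

The following subset of $Y$ will play the role of the boundary. For a non-zero
symmetric bilinear form $b$ on $V\otimes k$ let $Z_b\subset Y$ be the closed set
of Lagrangians on which $b$ vanishes identically. Let $Z$ be the union of the
$Z_b$ over the finitely many such $b$ that are defined over $\FF_p$, and put
$U=Y-Z$.

\begin{lemma}\label{Z}
i) The set $Z$ has codimension at least $g$ in $Y$.

ii) For a general $v\in V\otimes k$ the variety $Y_v$ of Lagrangians containing
$v$ lies in $U$.
\end{lemma}

\begin{proof}
The dimension of $Z_b$ is upper semicontinuous on the projective space of forms,
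and it is constant on the orbits of $\Sp_{2g}(k)$. Every orbit closure contains a
point fixed by a Borel subgroup. As $p$ is odd, such a point is the square of a
linear form $x$. The set $Z_{x^2}$ consists of the Lagrangians contained in
$\ker x$ and has codimension $g$. This proves i). For ii) take $v$ with
$b(v,v)\neq0$ for all non-zero $b$ defined over $\FF_p$.
\end{proof}

\section{An integral form of the proportionality theorem}

A refinement of cone decompositions gives a representable proper birational
morphism of smooth stacks, and pullback along it is injective on integral
cohomology. So the tautological ring does not depend on the choice of $\At_g$,
and we take the cone decomposition to be projective.

Let $X=X_g$ be the corresponding compactification of
$X^\circ=\Gamma(p)\backslash\Hcal_g$, where $\Hcal_g$ is the Siegel upper half
space. It is a smooth projective variety with an action of $G$. The morphism
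$[X/G]\to\At_g$ only adds stabilizers along the boundary, and these are
$p$-groups. Hence $H^*(\At_g,\ZZ_\ell)=H^*_G(X,\ZZ_\ell)$. The proportionality
theorem \cite{M} and Siegel's volume formula give
\begin{equation}\label{degree}
d_g:=\int_X\lambda_1\cdots\lambda_g=|G|\prod_{i=1}^g\frac{u_i}{n_i}
=p^{g^2}\prod_{i=1}^g\frac{(p^{2i}-1)\,u_i}{n_i},
\end{equation}
see \cite{vdG}. By (\ref{staudt}), \emph{the integer $d_g$ is prime to $\ell$ if
and only if $\ell$ does not divide $u_1\cdots u_g$}. We shall see that, as far as
cohomology is concerned, there is an equivariant map of degree $d_g$ from $X$ to
$Y$.

Choose $N\ge3$ prime to $p\ell$ and put $\Gamma=\Sp_{2g}(\ZZ/Np^3)$. Let $X'$ be
the compactification of level $Np^3$ for the same cone decomposition, and let
$D'$ be its boundary. Put $O=W(k)[\zeta_{p^3}]$ and fix an embedding
$O\subset\CC$. Let $\Xcal$ be the normalization of the smooth compactification of
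level $N$ over $O$ in the covering of level $Np^3$ of its generic fibre. Thus
$\Xcal\otimes\CC=X'$. We need the following results of Pilloni and Stroh
\cite[\S1]{P-S}, which are also recalled in \cite{A}.

\smallskip
(a) The Hodge--Tate map of the $p^3$-torsion extends over the boundary to a
$\Gamma$-equivariant homomorphism
$\mathrm{HT}\colon(\ZZ/p^3)^{2g}\otimes\Ocal_{\Xcal}\to\EE/p^3\EE$. Its cokernel
is killed by $\zeta_p-1$, and hence by $p$.

(b) There is a canonical normalized blow-up $\Xcal'\to\Xcal$, centred in the
special fibre, on which the inverse image $\EE'\subset\EE$ of the image of
$\mathrm{HT}$ is locally free.
\smallskip

The scheme $\Xcal'$ is proper over $O$, the group $\Gamma$ acts on $\Xcal'$ and
on $\EE'$, and $p\EE\subset\EE'\subset\EE$. Let $\Dcal'\subset\Xcal'$ be the
closure of the boundary of the generic fibre.

\begin{lemma}\label{period}
There is a morphism $f\colon\Xcal'_k\to Y$, equivariant for $\Gamma\to G$, with
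an equivariant isomorphism $f^*\Qcal\cong\EE'_k$. It satisfies
$f(\Dcal'_k)\subset Z$.
\end{lemma}

\begin{proof}
As $p^3\EE\subset p^2\EE'$, the map $\mathrm{HT}$ induces an equivariant
surjection $V\otimes\Ocal\to\EE'_k$ on $\Xcal'_k$. We have to check that its
kernel is Lagrangian. For a symplectic basis $e_i,e_i'$ of $(\ZZ/p^3)^{2g}$
consider the section
$$
\beta=\sum_i\mathrm{HT}(e_i)\wedge\mathrm{HT}(e'_i)
$$
of $\Lambda^2\EE/p^3$ on $\Xcal$. It does not depend on the basis. At a generic
point of the special fibre of $\Xcal$ the abelian variety is ordinary. There
$\mathrm{HT}$ kills the points of the multiplicative part of the $p^3$-torsion.
These form a Lagrangian direct summand, so $\beta$ vanishes at that point. Since
$\Xcal$ is normal, $\Ocal_\Xcal/p^3$ has no embedded points, and so $\beta=0$.
On $\Xcal'$ the same expression in local lifts of the $\mathrm{HT}(e_i)$ and
$\mathrm{HT}(e'_i)$ therefore lies in
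$p^3\Lambda^2\EE\subset p\Lambda^2\EE'$. So our surjection kills the symplectic
bivector, which means that its kernel is Lagrangian. This defines $f$.

A component of $D'$ corresponds to a ray of the cone decomposition, generated by
a primitive integral symmetric matrix $\rho$. It is fixed pointwise by a
conjugate $\gamma\in\Gamma$ of
$\left(\begin{smallmatrix}1&\rho\\0&1\end{smallmatrix}\right)$, and so is its
closure in $\Xcal'$. The image of $\gamma$ in $G$ is $1+\nu$, where
$b(x,y)=\langle x,\nu y\rangle$ is a symmetric form on $V$. This form is non-zero
because $\rho$ is primitive. If a Lagrangian $W$ is fixed by $1+\nu$, then
$\nu W\subset W=W^\perp$, that is, $W\in Z_b$. The last assertion thus follows
from the equivariance of $f$.
\end{proof}

\begin{theorem}\label{proportionality}
There is a homomorphism of $H^*(G,\ZZ_\ell)$-algebras
$$
\phi\colon H^*_G(Y,\ZZ_\ell)\to H^*(\At_g,\ZZ_\ell)
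$$
which sends $c_i(\Qcal)$ to $\lambda_i$. If $\ell$ does not divide
$u_1\cdots u_g$, then $\phi$ is a split injection of graded groups, and its
composite with the restriction to $\Acal_g$ is injective in degrees $<2g$.
\end{theorem}

\begin{proof}
All coefficients are $\ZZ_\ell$. Proper base change gives $\Gamma$-equivariant
maps
$$
R\Gamma(Y)\xrightarrow{f^*}R\Gamma(\Xcal'_k)\cong R\Gamma(\Xcal')\to R\Gamma(X').
$$
By Lemma \ref{period} we get in the same way a map from
$R\Gamma(Y,Z)=R\Gamma_c(U)$ to $R\Gamma(X',D')$. The kernel $\Delta$ of
$\Gamma\to G$ acts trivially on $Y$. It acts on $X'$ with quotient $X$, and its
stabilizers are abelian groups killed by $Np^2$. So the derived
$\Delta$-invariants of $R\Gamma(X')$ and $R\Gamma(X',D')$ are $R\Gamma(X)$ and
$R\Gamma_c(X^\circ)$. We obtain the first of the following two commutative
squares in the derived category of $\ZZ_\ell[G]$-modules:
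\begin{equation}\label{squares}
\begin{CD}
R\Gamma_c(U)@>>>R\Gamma_c(X^\circ)\\
@VVV @VVV\\
R\Gamma(Y)@>{\phi}>>R\Gamma(X)
\end{CD}
\qquad\qquad
\begin{CD}
R\Gamma(X)@>{\psi}>>R\Gamma(Y)\\
@VVV @VVV\\
R\Gamma(X^\circ)@>>>R\Gamma(U).
\end{CD}
\end{equation}
The varieties $X$ and $Y$ are smooth and proper of the same dimension, and the
second square is the Poincar\'e dual of the first.

On cohomology, both ordinary and equivariant, $\phi$ is composed of pullbacks and
their inverses. It is therefore a homomorphism of algebras. It sends
$c_i(\Qcal)$ to $\lambda_i$, because the equivariant bundle $\EE'$ has special
fibre $f^*\Qcal$ and generic fibre $\EE$. By (\ref{degree}) we get
$$
\int_X\phi(x)\phi(y)=d_g\int_Yxy\qquad\text{for } x,y\in H^*(Y).
$$
Hence $\psi\phi$ acts on $H^*(Y)$ as multiplication by $d_g$.

Suppose now that $\ell\nmid u_1\cdots u_g$, so that $d_g$ is a unit. Then
$\psi\phi$ is an automorphism of $R\Gamma(Y)$ in the derived category of
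$\ZZ_\ell[G]$-modules. It induces an automorphism of $H^*_G(Y)$, and so $\phi$ is
a split injection. Finally, let $x\in H^j_G(Y)$ with $j<2g$ be such that
$\phi(x)$ vanishes on $\Acal_g=[X^\circ/G]$. By the second square $\psi\phi(x)$
vanishes in $H^j_G(U)$. By Lemma \ref{Z} and purity, the equivariant cohomology
of $Y$ with supports in $Z$ is zero in degrees $<2g$. So $\psi\phi(x)=0$, and
hence $x=0$.
\end{proof}

The proof also gives a statement without the group, which we use below.

\begin{corollary}\label{level}
Let $K$ be $\FF_\ell$ or $\QQ_\ell$, and suppose that $d_g\neq0$ in $K$. Then
$S_g\otimes K\to H^*(X,K)$ is injective, and the kernel of
$S_g\otimes K\to H^*(X^\circ,K)$ is contained in $(\lambda_g)$.
\end{corollary}

\begin{proof}
We have $S_g\otimes K=H^*(Y,K)$, and $\psi\phi=d_g$ on this ring. If $\phi(x)$
vanishes on $X^\circ$, then $x$ vanishes on $U$ by (\ref{squares}). It then
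vanishes on the variety $Y_v$ of Lemma \ref{Z}, whose cohomology is
$S_g/(\lambda_g)\otimes K$.
\end{proof}

\section{The relations at a regular prime}

\begin{theorem}\label{regular}
We have $n_ir_{2i}=0$ in $H^*(\At_g,\ZZ)$. Suppose that $\ell$ does not divide
$u_1\cdots u_g$, as is the case for all $g$ if $\ell$ is regular. Then
$T_g\otimes\ZZ_\ell\to H^*(\At_g,\ZZ_\ell)$ is injective, and
$T_g\otimes\ZZ_\ell\to H^*(\Acal_g,\ZZ_\ell)$ is injective in degrees $<2g$.
\end{theorem}

\begin{proof}
The cohomology groups are finitely generated, so the relations can be checked at
each prime separately. Everything now follows from Proposition \ref{model} and
Theorem \ref{proportionality}.
\end{proof}

\begin{corollary}\label{order}
The class $r_{2i}$ has order exactly $n_i$ on $\At_g$ for $g\ge i$, and on
$\Acal_g$ for $g>2i$.
\end{corollary}

\begin{proof}
The order divides $n_i$, and Theorem \ref{regular} with $\ell=2$ gives its
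$2$-part. For the odd part use the lower bound $n_i/2$ of
\cite[Prop.\ 3.2]{E-G}.
\end{proof}

\begin{remark}
This decides, for $g>2i$, the factor $2$ left open by Propositions 3.1 and 3.2 of
\cite{E-G}. The value $n_i/2$ printed in Theorem 3.4 of that paper is correct for
$g=1$, but not in general.
\end{remark}

In suitable characteristics we also get the tautological subring of the Chow
ring.

\begin{corollary}
Let $\ell$ be regular and let $p$ be as in the second section. The subring of
$CH^*(\At_g\otimes k)\otimes\ZZ_\ell$ generated by the $\lambda_i$ is
$T_g\otimes\ZZ_\ell$.
\end{corollary}

\begin{proof}
In characteristic $p$ the logarithmic de Rham bundle has a Hodge filtration with
quotients $\EE$ and $\EE^\vee$. It also has a conjugate filtration whose
quotients are their Frobenius pullbacks, see \cite{E-G2}. Hence
$(p^{2i}-1)r_{2i}=0$ in the Chow ring, and by (\ref{staudt}) the subring is a
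quotient of $T_g\otimes\ZZ_\ell$. Smooth and proper base change, applied
equivariantly to the compactification of level $N$, identifies
$H^*(\At_g\otimes k,\ZZ_\ell)$ with $H^*(\At_g,\ZZ_\ell)$. So there are no
further relations by Theorem \ref{regular}.
\end{proof}

\section{The relations modulo an odd prime}

In this section $\ell$ is odd. We remove the restriction on the degree for
$\Acal_g$ and weaken the hypothesis on the numerators $u_i$. We begin with a
lemma which is due to Sullivan \cite{Su}.

\begin{lemma}\label{sullivan}
We have $n_g\lambda_g=0$ in $H^*(\Acal_g,\ZZ_\ell)$.
\end{lemma}

\begin{proof}
Multiplication by $p$ on the universal abelian variety induces an automorphism
$[p]^*$ of the $\ZZ_\ell$-cohomology, as it does so on the fibres. Since
$[p]_*[p]^*=p^{2g}$, we also have $[p]^*[p]_*=p^{2g}$. The class $\epsilon$ of
the zero section satisfies $[p]_*\epsilon=\epsilon$, so
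$[p]^*\epsilon=p^{2g}\epsilon$. Restricting to the zero section gives
$(p^{2g}-1)\lambda_g=0$.
\end{proof}

A \emph{CM type} is a set $\Phi\subset\FF_\ell^*$ of representatives for
$\FF_\ell^*/\{\pm1\}$. Let $C$ be a cyclic group of order $\ell$. We identify its
characters with $\FF_\ell$, and write $y\in H^2(C,\FF_\ell)$ for the Chern class
of the character $1$. For every CM type $\Phi$ there is a principally polarized
abelian variety $B_\Phi$ of dimension $h$ on which $C$ acts with characters
$\Phi$ on the cotangent space, see \cite[Prop.\ 4.7]{FGV}.

\begin{theorem}\label{modl}
Write $g=mh+s$ with $0\le s<h$, and suppose that $\ell$ does not divide
$u_1\cdots u_s$.

i) The maps $T_g/\ell\to H^*(\At_g,\FF_\ell)$ and
$T^\circ_g/\ell\to H^*(\Acal_g,\FF_\ell)$ are injective.

ii) If $g<\ell h$, then the maps $T_g\otimes\ZZ_\ell\to H^*(\At_g,\ZZ_\ell)$ and
$T^\circ_g\otimes\ZZ_\ell\to H^*(\Acal_g,\ZZ_\ell)$ are injective.
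\end{theorem}

\begin{proof}
Our cone decomposition induces one in genus $s$, which we use to define $X_s$.
Let $\Phi=(\Phi_1,\ldots,\Phi_m)$ be a sequence of CM types. Taking the product
with $B_{\Phi_1}\times\ldots\times B_{\Phi_m}$ gives a morphism
$X_s\times BC^m\to\At_g$, see \cite[IV.5.7]{F-C}. It sends
$X_s^\circ\times BC^m$ to $\Acal_g$. Put
$P_g(t)=t^g+\lambda_1t^{g-1}+\ldots+\lambda_g$. This polynomial pulls back to
\begin{equation}\label{factor}
P_s(t)\prod_{j=1}^m\prod_{a\in\Phi_j}(t+ay_j).
\end{equation}
This formula defines a homomorphism
$$
\alpha\colon T_g/\ell\to\prod_\Phi S_s\otimes\FF_\ell[y_1,\ldots,y_m].
$$
By Corollary \ref{level} each factor embeds in $H^*(X_s\times BC^m,\FF_\ell)$.
For the first assertion it is therefore enough to show that $\alpha$ is
injective.

The ring $T_g/\ell$ is the quotient of $\FF_\ell[\lambda_1,\ldots,\lambda_g]$ by
the $r_{2i}$ with $h\nmid i$. It is free over
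$R=\FF_\ell[r_{2h},r_{4h},\ldots,r_{2mh}]$. Every component of $\alpha$ embeds
$R$ in the field $L=\FF_\ell(y_1,\ldots,y_m)$ in the same way, namely by
\begin{equation}\label{product}
(-1)^gP_g(t)P_g(-t)=t^{2s}\prod_{j=1}^m(t^{\ell-1}-y_j^{\ell-1}).
\end{equation}
So $T_g/\ell$ embeds in the finite $L$-algebra $(T_g/\ell)\otimes_RL$, which
classifies the monic solutions $P_g$ of (\ref{product}) of degree $g$. The
factors $t^{2s}$ and $t+ay_j$ of the right-hand side are pairwise coprime in
$L[t]$. Hence a solution over a local $L$-algebra can be written uniquely in the
form (\ref{factor}), with $P_s$ monic and $(-1)^sP_s(t)P_s(-t)=t^{2s}$. Thus
$\alpha$ induces an isomorphism
$(T_g/\ell)\otimes_RL\cong\prod_\Phi S_s\otimes L$, and $\alpha$ is injective.

We turn to $\Acal_g$. If $s=0$, then $T_g^\circ/\ell=T_g/\ell$ and $X_s$ is a
point, so the argument above applies as it stands. If $s>0$, then $\ell\nmid n_g$
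and $T^\circ_g/\ell=T_g/(\ell,\lambda_g)=T_{g-1}/\ell$, which is again free over
$R$. The condition $P_g(0)=0$ is equivalent to $P_s(0)=0$. So $T_g^\circ/\ell$
embeds in $\prod_\Phi S_s/(\lambda_s)\otimes\FF_\ell[y_1,\ldots,y_m]$, and the
second part of Corollary \ref{level} completes the proof of i).

For ii), Corollary \ref{level} with $K=\QQ_\ell$ shows that both kernels are
torsion. If $g<\ell h$, then no $n_i$ with $i\le g$ is divisible by $\ell^2$. By
the freeness noted in the second section, the torsion of $T_g\otimes\ZZ_\ell$ and
of $T_g^\circ\otimes\ZZ_\ell$ is then killed by $\ell$. It therefore injects into
the reduction modulo $\ell$, and ii) follows from i).
\end{proof}

\begin{corollary}\label{33}
For $g\le33$ the map $T_g\to H^*(\At_g,\ZZ)$ is injective.
\end{corollary}

\begin{proof}
The kernel is torsion, and $T_g$ has $\ell$-torsion only for $\ell\le2g+1$.
Regular primes are covered by Theorem \ref{regular}. The irregular primes up to
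$67$ are $37$, $59$ and $67$, and the first numerators they divide are $u_{16}$,
$u_{22}$ and $u_{29}$. For $h\le g\le33$ the remainder $s$ is at most $15$, $4$
and $0$ respectively. So Theorem \ref{modl} applies.
\end{proof}

\begin{example}
i) For $g=1$ we recover $H^*(\At_1,\ZZ)=\ZZ[\lambda_1]/(24\lambda_1^2)$, a ring
which is entirely tautological. On $\Acal_1$ we have $12\lambda_1=0$, so Theorem
\ref{modl} ii) has no direct analogue for $\ell=2$.

ii) The integral tautological ring of $\At_2$ is
$\ZZ[\lambda_1,\lambda_2]/(24(\lambda_1^2-2\lambda_2),\,240\lambda_2^2)$.

iii) The integral tautological ring of $\At_3$ is
$$
\ZZ[\lambda_1,\lambda_2,\lambda_3]/\bigl(24(\lambda_1^2-2\lambda_2),\
240(\lambda_2^2-2\lambda_1\lambda_3),\ 504\lambda_3^2\bigr).
$$

iv) For $g\le9$ the tautological ring of $\Acal_g$ with coefficients in
$\ZZ[1/6]$ is $T_g^\circ[1/6]$.
\end{example}

\section{An extra relation at an irregular prime}

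Now let $\ell$ be irregular. Choose $s<h$ with $\ell\mid u_s$, and put $g=h+s$.
Then the degree $d_s$ is divisible by $\ell$. We shall turn this into a relation
on $\At_g$ by writing down a class which is only seen on the products
$X_s\times B_\Phi$.

Put $r=r_{2h}$ and $M=s(s+1)/2$. In $T_g\otimes\ZZ_\ell$ we have $\ell r=0$, and
$r_{2i}=0$ for $i\ne h$. Let $\pi_j$ denote the $j$-th power sum of the Chern
roots. As $s<\ell$, there is a polynomial $\sigma$ with $\ell$-integral
coefficients, of degree at most $M$, such that
$c_1\cdots c_s=\sigma(\pi_1,\ldots,\pi_s)$ for bundles of rank $s$. We define a
homogeneous polynomial in the $\lambda_i$ by
$$
w=r^M\,\sigma\Bigl(\pi_1+\frac{\pi_{1+2h}}{r},\ \ldots,\
\pi_s+\frac{\pi_{s+2h}}{r}\Bigr).
$$

\begin{lemma}\label{w}
Let $F$ be a complex projective variety with trivial action of $C$. Let
$\Ecal=\Ecal_0\oplus\Ecal_1$ be a $C$-equivariant bundle on $F$, where $\Ecal_0$
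is the invariant part and has rank $s$, and $\Ecal_1$ has rank $h$. Suppose that
$r_{2i}(\Ecal)=0$ in $H^*_C(F,\FF_\ell)$ for $i\neq h$. Then $r(\Ecal)$ is a unit
in $H^*_C(F,\FF_\ell)[y^{-1}]$, and
$$
w(\Ecal)=r(\Ecal)^M\,c_1(\Ecal_0)\cdots c_s(\Ecal_0).
$$
\end{lemma}

\begin{proof}
We use the splitting principle and invert $y$, which is not a zero divisor. Every
Chern root $x$ of $\Ecal$ satisfies $x^{2s}(x^{2h}+r)=0$. The roots of $\Ecal_1$
are units, so they satisfy $x^{2h}=-r$, and $r$ is a unit. The roots of
$\Ecal_0$ are nilpotent. They therefore satisfy $x^{2s}=0$, and hence $x^{2h}=0$.
It follows that $\pi_j+\pi_{j+2h}/r=\sum_xx^j(1+x^{2h}/r)$ is the $j$-th power
sum of the roots of $\Ecal_0$.
\end{proof}

\begin{proposition}\label{extra}
For large $n$ the element $r^nw$ is non-zero in $T_g\otimes\ZZ_\ell$, but it
vanishes in $H^*(\At_g,\ZZ_\ell)$.
\end{proposition}

\begin{proof}
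Apply Lemma \ref{w} to the complex Lagrangian Grassmannian of genus $s$, with
$\Ecal_0$ its tautological quotient bundle and $\Ecal_1$ the sum of the
characters in a CM type. This shows that a component
$T_g/\ell\to S_s\otimes\FF_\ell[y]$ of $\alpha$ sends $r^nw$ to
$(-y^{2h})^{n+M}\lambda_1\cdots\lambda_s$, which is not zero.

For the vanishing, note that $g<2h$. By (\ref{staudt}) an $\ell$-Sylow subgroup
$C$ of $G$ then has order $\ell$. The restriction
$$
H^j_G(X,\FF_\ell)\to H^j_C(X,\FF_\ell)\to H^j_C(X^C,\FF_\ell)
$$
is injective for $j>2\dim X$. We shall show that $w$ restricts to zero on each
connected component $F$ of $X^C$. Then $r^{n-1}w$ is divisible by $\ell$ in
$H^*(\At_g,\ZZ_\ell)$ for large $n$, and $\ell r=0$ gives $r^nw=0$.

Let $x$ be a point of $F$ and let $a_1,\ldots,a_g$ be the characters of $C$ on
$\EE_x$. The class $r$ is the pullback of $c_{2h}(V)$. This class is non-zero by
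Proposition \ref{model}, and so is its restriction to the Sylow subgroup. Hence
$\prod_i(1-a_i^2y^2)=1+cy^{2h}$ with $c\in\FF_\ell^*$. This polynomial is
separable, so exactly $h$ of the $a_i$ are non-zero, and they form a CM type.
Thus the invariant part $\EE_0$ of $\EE|_F$ has rank $s$. By Lemma \ref{w} it
remains to show that
\begin{equation}\label{goal}
c_1(\EE_0)\cdots c_s(\EE_0)=0\quad\text{in } H^{2M}(F,\FF_\ell).
\end{equation}

We first compute the dimension of the smooth variety $F$. Let $D$ be the boundary
of $X$. The invariant part of $\Omega^1_X(\log D)_x=\Sym^2\EE_x$ is
$\Sym^2\EE_{0,x}$, which has dimension $M$. As a virtual representation of $C$,
the difference $\Omega^1_{X,x}-\Omega^1_X(\log D)_x$ is the sum of the conormal
lines of the branches of $D$ at $x$, minus the permutation representation on
these branches. A free orbit of branches contributes the regular representation
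to both terms. Hence $\dim F=M-e$, where $e$ is the number of fixed branches on
whose conormal line $C$ acts non-trivially. If $e>0$, then (\ref{goal}) holds for
reasons of degree. If $e=0$, then $\dim F=M$ and $F$ is tangent to no branch of
$D$ at $x$. So $F$ meets $X^\circ$, and we may assume $x\in X^\circ$.

Lift $x$ to $\tau\in\Hcal_g$. A generator of $C$ lifts to an element
$\gamma\in\Sp_{2g}(\ZZ)$ which fixes $\tau$. It has order $\ell$, because the
stabilizer of a point of $\Hcal_g$ injects into $G$. For the same reason, an
element of $\Gamma(p)$ which carries one point of $\Hcal_g^\gamma$ to another
commutes with $\gamma$. So $F\cap X^\circ$ is the quotient of $\Hcal_g^\gamma$ by
the centralizer of $\gamma$ in $\Gamma(p)$.

Let $\Lambda_0\subset\ZZ^{2g}$ be the lattice fixed by $\gamma$. Its orthogonal
complement $\Lambda_1$ is a $\ZZ[\zeta_\ell]$-module of rank one. The group
$\Lambda_1^\vee/\Lambda_1\cong\Lambda_0^\vee/\Lambda_0$ is a cyclic
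$\ZZ[\zeta_\ell]$-module on which $\zeta_\ell$ acts trivially, so its order
divides $\ell$. Its order is also a square, since the form is alternating. Hence
$\ZZ^{2g}=\Lambda_0\oplus\Lambda_1$, and both summands are unimodular. It follows
that $\Hcal_g^\gamma\cong\Hcal_s$ parametrizes the products $A\times B$, with $B$
a fixed principally polarized abelian variety of dimension $h$. The centralizer
of $\gamma$ in $\Sp(\Lambda_1)$ is finite, so its centralizer in $\Gamma(p)$ is
the subgroup of level $p$ of $\Sp(\Lambda_0)$. Thus $F\cap X^\circ\cong X_s^\circ$.

The product with $B$ defines a morphism $X_s\to\At_g$. It lifts to $X$, because
$X_s$ is normal and $X$ is finite over $\At_g$. We get a birational morphism
$X_s\to F$ under which $\EE_0$ pulls back to the Hodge bundle. Therefore
$$
\int_Fc_1(\EE_0)\cdots c_s(\EE_0)=d_s .
$$
This is divisible by $\ell$ by (\ref{degree}), which proves (\ref{goal}).
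\end{proof}

\begin{theorem}\label{main}
A prime $\ell$ is regular if and only if, for every $g$, the tautological ring of
$\At_g$ with coefficients in $\ZZ_\ell$ is
$$
\ZZ_\ell[\lambda_1,\ldots,\lambda_g]/(n_1r_2,\,n_2r_4,\ldots,n_gr_{2g}).
$$
The same presentation holds over $\ZZ$ for $g\le33$, and it fails for $g=34$.
\end{theorem}

\begin{proof}
Combine Theorem \ref{regular}, Corollary \ref{33} and Proposition \ref{extra}.
For $\ell=37$ we have $h=18$ and $s=16$, so that $g=34$.
\end{proof}

\end{document}
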